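\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\opL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Optimal multiplier theorems on the Grushin sphere]{Optimal $L^p$ multiplier and Bochner--Riesz theorems on the Grushin sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $p\in(1,\infty)$ we find the exact order of $L^2$ Sobolev smoothness required in a Mihlin--H\"ormander theorem for the Grushin operator on the two-dimensional sphere, and the exact range of $L^p$ boundedness of its Bochner--Riesz means, endpoints included. The answer is not the Euclidean one: the Carleson--Sj\"olin exponent $4$ is replaced by $8/3$, and for $8/3<p<\infty$ the means of critical order are bounded.
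\end{abstract}

\maketitle

\section{Introduction}

The Grushin operator $-\partial_u^2-u^2\partial_v^2$ on $\RR^2$ \cite{G} is the simplest sum of squares that is hypoelliptic but not elliptic. It has long served as a test case for the theory of spectral multipliers (see \cite{MSi,MMu,DaM}). We study its counterpart on the unit sphere $\sph\subset\RR^3$, given in terms of the latitude $\theta$ and the longitude $\varphi$ by
\[
\opL=-\frac1{\cos\theta}\,\partial_\theta\cos\theta\,\partial_\theta-\tan^2\theta\,\partial_\varphi^2 .
\]
This operator is self-adjoint for the surface measure and elliptic off the equator. The spherical harmonics $Y_{\ell,m}$ are its eigenfunctions, with eigenvalues $\ell(\ell+1)-m^2$.

Fix $\beta\in C_c^\infty((1/2,2))$ with $\sum_{k\in\mathbb Z}\beta(2^{-k}\cdot)=1$ on $(0,\infty)$. By a multiplier we mean a bounded function $F:[0,\infty)\to\mathbb C$ that is continuous on $(0,\infty)$. Consider the estimate
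\begin{equation}\label{eq:MH}
\|F(\opL)\|_{L^p(\sph)\to L^p(\sph)}\le C\sup_{t\ge0}\|F(t\,\cdot)\,\beta\|_{L^2_s},
\end{equation}
where $L^2_s$ is the Sobolev space of order $s$ on $\RR$. Casarino, Ciatti and Martini \cite[Theorem 1.1]{CCM} proved \eqref{eq:MH} for $s>1$ and $1<p<\infty$, together with a weak type $(1,1)$ bound. They also showed that the Bochner--Riesz means $(1-t\opL)_+^\delta$ are uniformly bounded on $L^p$ when $1\le p\le\infty$ and $\delta>|1/2-1/p|$. These conditions are optimal at $p=1$. For a given $p$, interpolation improves the first one to $s>1/2+|1/2-1/p|$, and we know of no better result.

We solve both problems for every $p$. Set
\[
s(p)=\frac13+\frac43\left|\frac12-\frac1p\right|.
\]

\begin{theorem}\label{thm:MH}
Let $1<p<\infty$ and $s>0$. The estimate \eqref{eq:MH} holds for all multipliers $F$ if and only if
\[
s>1/2\qquad\text{and}\qquad s\ge s(p).
\]
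In that case it also holds with $L^2_s$ replaced by the larger Besov space $B^s_{2,\infty}$.
\end{theorem}

\begin{theorem}\label{thm:BR}
Let $\delta\ge0$ and $1<p<\infty$, $p\ne2$. The means $(1-t\opL)_+^\delta$ are bounded on $L^p(\sph)$ uniformly in $t>0$ if and only if
\[
\delta>0\qquad\text{and}\qquad \delta\ge\frac43\left|\frac12-\frac1p\right|-\frac16 .
\]
For $p\in\{1,\infty\}$ they are uniformly bounded if and only if $\delta>1/2$.
\end{theorem}

The last sentence of Theorem \ref{thm:BR} is known from \cite{CCM} and transplantation, and is included for completeness. The conditions $s>1/2$ and $\delta>0$ alone suffice exactly when $8/5\le p\le8/3$. For the Laplacian on $\RR^2$ the corresponding interval is $[4/3,4]$ \cite{CSj,Ca,CGT}, and outside it the means of critical order are unbounded. For instance, on $L^4(\sph)$ the order $\delta=1/6$ is admissible and no smaller order is, whereas \cite{CCM} requires $\delta>1/4$ and in the Euclidean plane every $\delta>0$ works.

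Previous sharp $p$-specific results for subelliptic operators all feature the Euclidean threshold for the topological dimension, which is always a lower bound \cite{MMN}. For Grushin operators on $\RR^{d_1}\times\RR^{d_2}$, Chen and Ouhabaz \cite{COu} and Niedorf \cite{N} treat the range $p\le\min\{2d_1/(d_1+2),\,2(d_2+1)/(d_2+3)\}$, which contains no $p>1$ when $d_1=1$ or $d_2=1$. On Heisenberg groups of dimension $d$, M\"uller, Niedorf, Seeger and Stovall \cite{MNSS} recently reached the Euclidean threshold for $p\le2(d+1)/(d+4)$, by means of square functions for the wave propagator. The results for higher-dimensional Grushin spheres in \cite{CCM2} rest on $L^1$ bounds. Our theorems show that the Euclidean threshold can fail, even though it is correct at $p=1$. The closest precedent known to us is the non-Euclidean necessary condition found by Lee and Ryu \cite{LR} for Hermite expansions.

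The exponent $8/3$ has a geometric origin. The geodesics through a point of the equator all follow its meridian up to an error $O(|\theta|^3)$. Waves of frequency $\lambda$ can therefore focus on a box of size $\lambda^{-1/3}\times\lambda^{-1}$.

\medskip

The positive results follow from square function estimates for the wave propagator. For short times we adapt H\"ormander's proof of the Carleson--Sj\"olin theorem \cite{Ho} to a curvature that vanishes like $\theta^2$. The output is controlled by phase space norms inspired by the Hardy spaces for Fourier integral operators \cite{Sm,HPR} and the wave envelopes of \cite{GWZ}. Long times are the main difficulty. On a general compact surface they are handled by spectral cluster bounds, which give sharp results only in the Stein--Tomas range \cite{SeSo}. Here we use the integrability of $\opL$: the phase space norms are stable under a two-parameter unitary group, and transference in the sense of \cite{CW} reduces all times to a constant coefficient problem. The scales are then summed in the spirit of \cite{Se} and, at the endpoint, of \cite{RS}. We do not address weak type $(1,1)$ bounds for $\delta=1/2$, nor spheres of higher dimension.

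\medskip

Section \ref{s:prelim} contains background and parametrices. Sections \ref{s:osc} and \ref{s:square} treat short and arbitrary times respectively. Sufficiency in the two theorems is proved in Section \ref{s:mult}, and necessity in Section \ref{s:sharp}.

We write $a\lesssim b$ for $a\le Cb$, and $a\simeq b$ if also $b\lesssim a$. The letters $\eps$ and $M$ denote arbitrarily small and arbitrarily large positive exponents, on which constants may depend. Dyadic numbers are the elements of $2^{\mathbb Z}$. The estimates of Sections \ref{s:prelim}--\ref{s:square} hold, with the same proofs, for functions with values in a Hilbert space, products being read as tensor products.

\section{Preliminaries}\label{s:prelim}

\subsection{The Grushin sphere}
Let $\Delta\ge0$ be the Laplace--Beltrami operator, and set
\[
T=-i\partial_\varphi,\qquad \Lambda=\sqrt{\Delta+1/4},\qquad H=\sqrt{\opL+1/4}.
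\]
On $Y_{\ell,m}$ these act as $m$, $\ell+1/2$ and $\omega_{\ell,m}=((\ell+1/2)^2-m^2)^{1/2}$. Note that $\omega_{\ell,m}^2\ge|m|$.

By \cite[Proposition 2.1]{CCM}, the control distance of $\opL$ and the measure $V(z,r)$ of the ball $B(z,r)$ satisfy
\begin{gather}
\dist(z,z')\simeq|\theta-\theta'|+\min\Big\{|\varphi-\varphi'|^{1/2},\frac{|\varphi-\varphi'|}{\max\{|\tan\theta|,|\tan\theta'|\}}\Big\},\label{eq:dist}\\
V(z,r)\simeq\min\{1,r^2\max\{r,|\theta|\}\}.\notag
\end{gather}
The operator $\cos(t\sqrt\opL)$ enlarges supports by at most $|t|$ \cite[\S2.1]{CCM}. By the Paley--Wiener theorem, so does $\cos(tH)$. Define
\[
\cA_rg(z)=V(z,r)^{-1}\int_\sph(1+\dist(z,z')/r)^{-M}g(z')\,dz'.
\]
By duality with the Hardy--Littlewood maximal theorem,
\begin{equation}\label{eq:Asum}
\Big\|\sum_k\cA_{r_k}g_k\Big\|_q\lesssim\Big\|\sum_kg_k\Big\|_q\qquad(g_k\ge0,\ 1\le q<\infty).
\end{equation}
Let $\chi\in C_c^\infty((0,\infty))$. The Gaussian heat kernel bounds of \cite[\S5]{CCM} give $|\chi(H/\lambda)f|\lesssim\cA_{1/\lambda}|f|$. The multiplier theorem of \cite{CCM}, Khintchine's inequality and duality give, for $1<p<\infty$ and sums over dyadic $\lambda$,
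\begin{equation}\label{eq:LP}
\begin{split}
\Big\|\Big(\sum|\chi(H/\lambda)f|^2\Big)^{1/2}\Big\|_p&\lesssim\|f\|_p,\\
\Big\|\sum\chi(H/\lambda)v_\lambda\Big\|_p&\lesssim\Big\|\Big(\sum|v_\lambda|^2\Big)^{1/2}\Big\|_p .
\end{split}
\end{equation}
Finally, by \cite[Lemma 2.5]{CCM}, if $f$ is orthogonal to the kernel of $T$, then
\begin{equation}\label{eq:tan}
\|(\tan\theta)f\|_2\le\|H|T|^{-1}f\|_2 .
\end{equation}

\subsection{Rescaling and parametrices}
Let $r,h\in(0,1]$. No constant below depends on $r$ or $h$. Put
\[
Q=rH,\qquad P=r^2T,\qquad \Psi=\psi(hQ,hP),
\]
where $\psi\in C_c^\infty((0,\infty)\times\RR)$ is a fixed function of variables $(\omega,\eta)$. We write $\tilde\Psi$ for an operator of the same kind with $\tilde\psi=1$ near $\supp\psi$.

To each point $z=(\theta,\varphi)$ we attach a chart $\kappa_z$, defined on the disc $|x|<1/4$ in $\RR^2$. If $|\theta|\le\pi/3$, then
\[
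\kappa_z(x)=(\theta+rx_1,\ \varphi+r\max\{r,|\theta|\}x_2).
\]
Otherwise $\kappa_z(x)$ is the point of the same hemisphere whose projection on the equatorial plane is $e^{i\varphi}(\cos\theta+r(x_1+ix_2))$. By \eqref{eq:dist}, the image of $\kappa_z$ lies between $B(z,cr)$ and $B(z,Cr)$. The following facts are read off from the formula for $\opL$.
\begin{itemize}
\item The transition maps and the coefficients of $Q^2$ and $P$ are bounded in $C^\infty$.
\item The surface measure is $V(z,r)$ times a uniformly smooth density $\simeq1$.
\item The operator $Q^2+P^2$ is uniformly elliptic. So is $Q^2$ on $\{|\theta|\ge cr\}$, for each $c>0$.
\end{itemize}
Let $\mathbf q^2$ and $\mathbf p$ be the principal symbols of $Q^2$ and $P$. Fix a smooth cutoff $\chi_0$, supported in $|x|\le1/8$ and equal to $1$ for $|x|\le1/16$, and put $f_z=\chi_0\cdot(f\circ\kappa_z)$. Then $\int_\sph\|f_z\|_q^q\,dz\simeq\|f\|_q^q$.

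In what follows, $b(\omega,\eta)$ is a real function, homogeneous of degree one and smooth near $\supp\psi$. Bounds on its derivatives refer to a fixed neighbourhood of $\supp\psi$.

\begin{lemma}\label{lem:off}
Suppose that the derivatives of $b$ are $O(N)$, where $N\ge1$. There is a constant $C_0$ such that, if $D\ge C_0N$ and $f$ vanishes on $B(z,Dr)$, then
\[
|e^{ib(Q,P)}\Psi f(z)|\lesssim(h/D)^MV(z,r)^{-1/2}\|f\|_2 .
\]
\end{lemma}

\begin{proof}
Extend $G(\omega,\eta)=e^{ib(\omega,\eta)}\psi(h\omega,h\eta)$ evenly in $\omega$. Then
\[
G(Q,P)=(2\pi)^{-2}\iint\hat G(t,s)\cos(tQ)e^{isP}\,dt\,ds,
\]
and integration by parts gives $|\hat G(t,s)|\lesssim h^{-2}(|(t,s)|/h)^{-M}$ for $|(t,s)|\ge CN$. The operator $\cos(tQ)e^{isP}$ moves supports by $O(r|t|+r|s|^{1/2})$, so only $|(t,s)|\gtrsim D$ contributes on $B(z,Dr/2)$. Hence $G(Q,P)f$ and $(Q^2+P^2)G(Q,P)f$ are $O((h/D)^M\|f\|_2)$ in $L^2$ of this ball. Now use elliptic regularity in the chart $\kappa_z$.
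\end{proof}

We call an operator $\mathcal R$ \emph{negligible} if $|\mathcal Rf|\lesssim h^M(\cA_r|f|^2)^{1/2}$ for all $M$. By a \emph{Fourier integral operator} we mean a finite sum of operators on $\RR^2$ with kernels
\[
h^{-2}\int e^{i(S(x,\xi)-y\cdot\xi)/h}A(x,y,\xi)\,d\xi .
\]
Here $A$ is smooth and compactly supported in $\{\xi\ne0\}$, and $S$ is real, homogeneous of degree one in $\xi$, and generates a canonical diffeomorphism $(S_\xi,\xi)\mapsto(x,S_x)$ near $\supp A$.

We also need operators of the form
\begin{equation}\label{eq:T}
\cT f(t,x)=h^{-2}\iiint e^{i\omega(t+\Phi(x,\sigma)-\Phi(y,\sigma))/h}A(t,x,y,\omega,\sigma)f(y)\,dy\,d\omega\,d\sigma .
\end{equation}
Here $A$ is smooth and compactly supported in $\{\omega>0\}$. Near its support, the real phase $\Phi$ satisfies $|\nabla\Phi\wedge\nabla\Phi_\sigma|\simeq1$, with $\nabla=\nabla_x$, and one of the conditions
\begin{enumerate}
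\item[(I)] $|\nabla\Phi_\sigma\wedge\nabla\Phi_{\sigma\sigma}|\simeq1$;
\item[(II)] $\Phi=\sigma x_2+\Phi_0(x_1,\sigma)$ and $\partial_{x_1}\partial_\sigma^2\Phi_0=(x_1-x^0)^2e(x_1,\sigma)$, with $|e|\simeq1$.
\end{enumerate}
All phases and amplitudes may depend on parameters, but range over bounded sets of $C^\infty$, with uniform support and nondegeneracy bounds.

\begin{lemma}\label{lem:par}
There are $c_0,c_1>0$, with $c_1\le c_0/2$, such that the following hold in every chart $\kappa_z$, up to negligible operators.
\begin{enumerate}
\item[(i)] Suppose that the derivatives of $b$ are bounded, and those of order at most two are at most $c_1$. On functions supported in $|y|\le1/8$, the operator $e^{ib(Q,P)}\Psi$ is a Fourier integral operator. Its canonical transformation is the Hamiltonian flow of $-b(\mathbf q,\mathbf p)$ at time one.
\item[(ii)] For $|t|,|x|\le c_1$, the function $e^{itQ}\Psi f(\kappa_z(x))$ is a finite sum of terms $\cT f_z(t,x)$. These are of type {\rm(I)} if $|\theta|>c_0r$. If $|\theta|\le c_0r$ they are of type {\rm(II)}, and $\{x_1=x^0\}$ is the equator.
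\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $Q^2+P^2$ is uniformly elliptic, the Helffer--Sj\"ostrand formula and a local parametrix for the resolvent apply as in \cite[Proposition 2.1]{BGT}. They show that a $C_c^\infty$ function of $h^2(Q^2+P^2)$, acting on functions supported in a chart, is a semiclassical pseudodifferential operator in that chart, up to an error $O(h^\infty)$ on $L^2(\sph)$. Write $\psi(\omega,\eta)=\int\psi_s(\omega^2+\eta^2)e^{is\eta}\,ds$, and note that $e^{ishP}$ is the flow of a smooth vector field for time $sh$. It follows that $\Psi$ is pseudodifferential in the same sense, with symbol supported where $(\mathbf q,\mathbf p)\in\supp\psi$.

The same applies to $B=(b\tilde\psi)(hQ,hP)$, and $e^{ib(Q,P)}\Psi=e^{iB/h}\Psi$. The WKB construction \cite[\S10.2]{Z} for $e^{isB/h}$, $0\le s\le1$, now gives the required operator. Its phase is homogeneous, because the flow preserves $\mathbf q$ and $\mathbf p$ and so stays where $\tilde\psi=1$.

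The construction only involves the coefficients in the chart, and the error is estimated in $L^2$ by Duhamel's formula and unitarity. Hence all bounds are uniform. Both the operator and its parametrix map $L^2$ into the Sobolev space of order two of any chart with norm $O(h^{-C})$. By interpolation, the error is $O(h^\infty)$ from $L^2$ to $L^\infty$ in the charts. Lemma \ref{lem:off} supplies its spatial decay.

(ii) We first solve $\mathbf q(x,\nabla\Phi)=1$ near $x=0$. If $|\theta|\le c_0r$, then $\mathbf p=\xi_2$ and $\mathbf q^2=\xi_1^2+v(x_1)\xi_2^2$, where $v(x_1)=r^{-2}\tan^2(\theta+rx_1)$. Take
\[
\Phi=\sigma x_2\pm\int_{x^0}^{x_1}(1-v(u)\sigma^2)^{1/2}\,du,\qquad x^0=-\theta/r .
\]
The relevant values of $\sigma=\eta/\omega$ are bounded, so $v\sigma^2\le1/2$ if $c_0$ and $|x|$ are small. Then $\nabla\Phi\wedge\nabla\Phi_\sigma=\pm(1-v\sigma^2)^{-1/2}$ and $\partial_{x_1}\partial_\sigma^2\Phi=\mp v(1-v\sigma^2)^{-3/2}$, which gives (II).

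If $|\theta|>c_0r$, then $\mathbf q$ is uniformly elliptic near $x=0$. Given a covector, rotate the coordinates so that $|\partial_{\xi_1}\mathbf q|\simeq1$ there, and solve with $\Phi=\sigma x_2$ on $x_1=0$. Then $\sigma\mapsto\nabla\Phi(x,\sigma)$ is a regular parametrisation of an arc of the ellipse $\mathbf q(x,\cdot)=1$. This gives $|\nabla\Phi\wedge\nabla\Phi_\sigma|\simeq1$ and (I).

In both cases, finitely many of the cones $\{\omega\nabla\Phi(x,\sigma)\}$ cover the support of the symbol of $\Psi$ near $x=0$. By Kuranishi's change of variables, a pseudodifferential operator supported in such a cone has the form \eqref{eq:T} with $t=0$. The phase in \eqref{eq:T} solves the eikonal equation for $e^{itQ}$, so the WKB construction gives \eqref{eq:T} for small $t$, with errors as above. By (i) and Lemma \ref{lem:off}, the part of $f$ outside a small fixed disc of the chart contributes negligibly when $c_1$ is small enough.
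\end{proof}

\section{Phase space norms and an oscillatory integral estimate}\label{s:osc}

Fix a Schwartz function $\zeta$ on $\RR^2$ with compactly supported Fourier transform and $\|\zeta\|_2=1/(2\pi)$. For $w=(x,\xi)\in\RR^4$, put
\[
\zeta_w(y)=h^{-3/2}e^{i(y-x)\cdot\xi/h}\zeta(h^{-1/2}(y-x)),\qquad Wf(w)=\langle f,\zeta_w\rangle .
\]
Then $W:L^2(\RR^2)\to L^2(\RR^4)$ is an isometry. Let $\rho\in[h^{1/2},1]$ be dyadic. Divide the $x$-plane into squares of side $\rho$, and the $\xi$-plane into $1/\rho$ equal sectors with vertex at the origin. A \emph{cell} $\Omega$ is the product of a square and a sector. Define
\[
m_f(\Omega)=\int_\Omega|Wf|^2,\qquad \|f\|_{X_\rho}^4=\rho^{-2}\sum_\Omega m_f(\Omega)^2 .
\]

\begin{lemma}\label{lem:X}
\begin{enumerate}
\item[(i)] We have $\|f\|_{X_\rho}\le\|f\|_4$. If $f$ is supported in the unit disc, then $\rho^{1/4}\|f\|_2\lesssim\|f\|_{X_\rho}\le\rho^{-1/2}\|f\|_2$.
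\item[(ii)] Fourier integral operators and their adjoints are bounded on $X_\rho$, uniformly in $\rho$. If $(\mathcal U_\tau)$ is a bounded family of such operators whose canonical graphs lie within $O(\rho)$ of a fixed one, then $(f_\tau)\mapsto(\mathcal U_\tau f_\tau)$ is bounded on $L^2(d\tau)$-valued $X_\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The masses of the cells over a square $B$ add up to $\int|f|^2\chi_B$, where $\chi_B\ge0$, $\int\chi_B=\rho^2$ and $\sum_B\chi_B=1$. The first bound follows by Cauchy--Schwarz. For the others, note that $\sum m_f(\Omega)=\|f\|_2^2$, and that half of this mass lies in $O(\rho^{-3})$ cells.

(ii) Let $\Gamma$ be the compact piece of the canonical graph that lies over the support of the amplitude. Integration by parts in $x,y,\xi$ at scale $h^{1/2}$ gives the standard bound (cf.\ \cite{Ta})
\begin{equation}\label{eq:packet}
|\langle\mathcal U\zeta_{w'},\zeta_w\rangle|\lesssim h^{-2}\big(1+h^{-1/2}\dist((w,w'),\Gamma)\big)^{-M},
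\end{equation}
with the Euclidean distance. By Cauchy--Schwarz,
\[
m_{\mathcal Uf}(\Omega)\lesssim\sum_{\Omega'}\big(1+\rho^{-1}\dist(\Omega\times\Omega',\Gamma)\big)^{-M}m_f(\Omega').
\]
The canonical transformation is homogeneous, so it acts in a bi-Lipschitz way on positions and directions. Hence this matrix has bounded row and column sums, and is bounded on $\ell^2$. In the case of a family, the same matrix works for every $\tau$, and we integrate in $\tau$.
\end{proof}

On the sphere we set $\|f\|_{X_\rho}^4=\int_\sph\|f_z\|_{X_\rho}^4\,dz$. This norm is invariant under the rotations $e^{isP}$. By Lemma \ref{lem:X}(i),
\begin{equation}\label{eq:Xsph}
\|f\|_{X_\rho}\lesssim\|f\|_4,\qquad \big\|(\cA_r|f|^2)^{1/2}\big\|_4\lesssim\rho^{-1/4}\|f\|_{X_\rho}.
\end{equation}
In particular, since $\rho\ge h^{1/2}$, negligible operators are bounded on $X_\rho$.

\begin{corollary}\label{cor:inv}
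If the derivatives of $b$ are $O(1)$, then $e^{ib(Q,P)}\Psi$ is bounded on $X_\rho$. If the derivatives of $b_\tau$ are $O(\rho)$, then $(f_\tau)\mapsto(e^{ib_\tau(Q,P)}\Psi f_\tau)$ is bounded on $L^2(d\tau)$-valued $X_\rho$.
\end{corollary}

\begin{proof}
Since $e^{ib(Q,P)}\Psi=(e^{ib(Q,P)/n}\tilde\Psi)^n\Psi$, we may assume that $b$ is small. Decompose $f$ by a partition of unity at scale $r$, and apply Lemmas \ref{lem:par}(i) and \ref{lem:X}(ii). A change of chart in the output variable preserves the class of Fourier integral operators.
\end{proof}

\begin{proposition}\label{prp:osc}
Let $\cT$ be as in \eqref{eq:T}, let $f$ be supported in the unit disc, and put $Gf(x)=\|\cT f(\cdot,x)\|_{L^2(\RR)}$. Then
\begin{equation}\label{eq:easy}
\|Gf\|_\infty\lesssim h^{-1/2}\|f\|_2,\qquad\text{and in case {\rm(II)}}\quad\int_{|x_1-x^0|\le a}(Gf)^2\lesssim a\|f\|_2^2 .
\end{equation}
In case {\rm(I)} let $\varpi=1$ and $R=1/h$. In case {\rm(II)} let $\varpi=(x_1-x^0)^2\one_{|x_1-x^0|\le a}$ and $R=a^3/h$, where $h^{1/3}\le a\le1$. Then
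\begin{equation}\label{eq:L4}
\int\varpi\,(Gf)^4\lesssim R^\eps\sum_{R^{-1/2}\le\rho\le1}\|f\|_{X_\rho}^4 .
\end{equation}
\end{proposition}

\begin{proof}
By a partition of unity and a Fourier series expansion in $(t,x)$, we may assume that $A=A(y,\omega,\sigma)$ has small support, and that $x$ is restricted to a small disc. In case (I) we replace $\varpi$ by a smooth cutoff to that disc. In case (II) we take $x^0=0$.

Define a function $g(t,s)$ through its unitary semiclassical Fourier transform,
\[
\hat g(\omega,\omega\sigma)=h^{-1}\int e^{-i\omega\Phi(y,\sigma)/h}A(y,\omega,\sigma)f(y)\,dy .
\]
Since $\nabla\Phi\wedge\nabla\Phi_\sigma\ne0$, the map $f\mapsto g$ is the adjoint of a Fourier integral operator, with $S=\omega\Phi(y,\eta/\omega)$. So $\|g\|_2\lesssim\|f\|_2$ and $\|g\|_{X_\rho}\lesssim\|f\|_{X_\rho}$. By Plancherel's theorem in $t$,
\[
Gf(x)^2\le2\pi\int|E_\omega g(x)|^2\,d\omega,\qquad E_\omega g(x)=h^{-1/2}\int e^{i\omega\Phi(x,\sigma)/h}\hat g(\omega,\omega\sigma)\,d\sigma .
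\]
Now \eqref{eq:easy} follows from Cauchy--Schwarz in $\sigma$ and from Plancherel's theorem in $x_2$. In proving \eqref{eq:L4} we may therefore assume that $h$ is small.

\emph{Step 1: a bilinear estimate.} For $\omega,\omega'\simeq1$, let
\[
\mathcal B\Xi(x)=h^{-1}\iint e^{i(\omega\Phi(x,\sigma)+\omega'\Phi(x,\sigma'))/h}\,\Xi(\sigma,\sigma')\,d\sigma\,d\sigma' ,
\]
with $\sigma,\sigma'$ in a small interval. We claim that
\begin{equation}\label{eq:bil}
\int\varpi\,|\mathcal B\Xi|^2\lesssim\log(2+R)\iint\frac{|\Xi(\sigma,\sigma')|^2}{R^{-1/2}+|\sigma-\sigma'|}\,d\sigma\,d\sigma' .
\end{equation}
By symmetry, assume that $u=\sigma-\sigma'\ge0$ on $\supp\Xi$. Put $\vartheta=\omega/(\omega+\omega')$ and $\mu=\vartheta\sigma+(1-\vartheta)\sigma'$. The phase is $(\omega+\omega')\Theta(x,\mu,u^2)/h$, where
\begin{equation}\label{eq:Theta}
\partial_\mu\Theta=\vartheta\Phi_\sigma(x,\sigma)+(1-\vartheta)\Phi_\sigma(x,\sigma'),\qquad
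\frac{\partial\Theta}{\partial(u^2)}=\frac{\vartheta(1-\vartheta)}{2u}\int_{\sigma'}^\sigma\Phi_{\sigma\sigma}.
\end{equation}
Let $\Theta_*(x)=\Theta(x,\mu,u^2)-\Theta(x,\tilde\mu,\tilde u^2)$.

In case (I), \eqref{eq:Theta} shows that $|\nabla\Theta_*|\simeq|\mu-\tilde\mu|+|u^2-\tilde u^2|$, and that the higher derivatives of $\Theta_*$ obey the same upper bound. So the kernel of $\mathcal B^*\varpi\mathcal B$ is
\[
O\big(R^2(1+R|\mu-\tilde\mu|+R|u^2-\tilde u^2|)^{-M}\big).
\]
Its integral in $\tilde\mu$ is $O(k(u,\tilde u))$, where $k(u,\tilde u)=R(1+R|u^2-\tilde u^2|)^{-1}$.

In case (II), Plancherel's theorem in $x_2$ reduces matters to $\mu=\tilde\mu$ and to the kernel $h^{-1}\int_{|x_1|\le a}x_1^2e^{i(\omega+\omega')\Theta_*/h}\,dx_1$. By \eqref{eq:Theta}, $\partial_{x_1}\Theta_*=(u^2-\tilde u^2)x_1^2e_*(x_1)$, with $|e_*|\simeq1$ and $|e_*'|\lesssim1$. The kernel is trivially $O(R)$, and one integration by parts shows that it is $O(|u^2-\tilde u^2|^{-1})$. So it is again $O(k(u,\tilde u))$.

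Since $\int_0^1k(u,\tilde u)\,d\tilde u\lesssim\log(2+R)/(R^{-1/2}+u)$, Schur's test gives \eqref{eq:bil}.

\emph{Step 2: localisation.} By \eqref{eq:packet}, $Wg$ has $L^2$ norm $O(h^M\|f\|_2)$ outside a fixed compact set $\mathcal K$ of points $(t,s,\omega,\omega\sigma)$, on which $\sigma$ lies in a small interval. By \eqref{eq:easy} we may discard this part. Let $\rho_0\le1$ be the least dyadic number not less than $\max\{R^{-1/2},h^{1/2-\eps}\}$. Since $R\le1/h$, we have $\rho_0\lesssim R^{\eps-1/2}$. Partition $\mathcal K$ into the sets
\[
\Pi_{\nu,n}=\mathcal K\cap\{\nu\le\sigma/\rho_0<\nu+1,\ n\le s/\rho_0<n+1\},
\]
and put $g_{\nu,n}=W^*(\one_{\Pi_{\nu,n}}Wg)$ and $m_{\nu,n}=\int_{\Pi_{\nu,n}}|Wg|^2$.

On $\supp\hat g_{\nu,n}$ we have $|\sigma-\nu\rho_0|\lesssim\rho_0$. Moreover $E_\omega g_{\nu,n}(x)=O(h^M\|f\|_2)$ unless $|\Phi_\sigma(x,\nu\rho_0)-n\rho_0|\lesssim\rho_0$. Indeed, when this condition fails, each integration by parts in $\sigma$ in $E_\omega\zeta_w$, $w\in\Pi_{\nu,n}$, gains $h^{1/2}/\rho_0\le h^\eps$. In the expansion of $E_\omega g\cdot E_{\omega'}g$ we may thus keep only the pairs with $|n-n'|\lesssim1+|\nu-\nu'|$.

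Group these pairs into classes $\mathcal P_\rho$, with $\rho_0\le\rho\le1$ and $\rho_0(1+|\nu-\nu'|)\simeq\rho$. Put $\Xi_\rho=\sum_{\mathcal P_\rho}\hat g_{\nu,n}\otimes\hat g_{\nu',n'}$. On $\supp\Xi_\rho$ we have $R^{-1/2}+|\sigma-\sigma'|\gtrsim R^{-\eps}\rho$. Since $W^*\otimes W^*$ is a contraction,
\[
\|\Xi_\rho\|_{L^2(\RR^4)}^2\le\sum_{\mathcal P_\rho}m_{\nu,n}m_{\nu',n'}\lesssim\rho^{-1}\sum_\Omega m_g(\Omega)^2=\rho\,\|g\|_{X_\rho}^4 .
\]
For the second inequality, note that both members of a pair lie over one square of side $O(\rho)$ in the $(\sigma,s)$-plane, and that the part of $\mathcal K$ over such a square meets $O(1/\rho)$ cells.

Now apply \eqref{eq:bil} to each $\Xi_\rho$ for fixed $\omega,\omega'$, integrate in $\omega,\omega'$, and sum over the $O(\log(2+R))$ values of $\rho$. This gives \eqref{eq:L4}, up to a term $O(h^M\|f\|_2^4)$ which is absorbed by $\|f\|_{X_1}^4$.
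\end{proof}

\section{Square function estimates for arbitrary times}\label{s:square}

We begin with constant coefficients. Let $\phi$ range over a bounded set of $C_c^\infty((0,\infty)^2)$, and let $\mathcal E_t$ be the operator on $\RR^2$ with Fourier multiplier $e^{it\sqrt{\xi_1\xi_2}}\phi(h\xi)$.

\begin{lemma}\label{lem:euc}
For $N\ge1$ and $h^{1/2}\le\rho\le1$,
\[
\int_{\RR^2}\Big(\frac1{N\rho^2}\int_{-N}^N\int_{|\tau'|\le\rho}|\mathcal E_tF(\tau+\tau')|^2\,d\tau'\,dt\Big)^2d\tau\lesssim(N/\rho)^\eps\|F\|_4^4 .
\]
\end{lemma}

\begin{proof}
Suppose first that $Nh\ge\rho^2$. Remove the average in $\tau'$ by Minkowski's inequality, and dilate by $N$, so that $|t|\le1$ and $h$ becomes $h/N$. The kernel is then rapidly decreasing at distance $\gg1$ from the diagonal. Near the diagonal it has the form \eqref{eq:T}, with the type (I) phase $\Phi=x_1/\sigma+x_2\sigma$. Proposition \ref{prp:osc} and Lemma \ref{lem:X}(i) give the bound $(N/h)^\eps\le(N/\rho)^{2\eps}$.

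Suppose now that $Nh<\rho^2$. Take $\chi\in C_c^\infty(\RR^2)$ with $\sum_{k\in\mathbb Z^2}\chi(\cdot-k)^2=1$. Put $F_k=\chi(\rho D-k)F$ and $w_\rho=\rho^{-2}(1+|\cdot|/\rho)^{-M}$. Since $Nh\rho^{-2}\le1$, on each frequency square of side $1/\rho$ the phase $t\sqrt{\xi_1\xi_2}$ is linear up to an error that is bounded and smooth at that scale. So the kernel of $\mathcal E_t\chi(\rho D-k)$ is $O(w_\rho(\cdot+tv_k))$, for some vector $v_k$ with $|v_k|\simeq1$. By almost orthogonality on discs of radius $\rho$, the expression in parentheses is at most a constant times
\[
\sum_k\frac1N\int_{-N}^N(w_\rho*|F_k|^2)(\tau+tv_k)\,dt .
\]
The integral of this function against $g\ge0$ is $\lesssim\int\sum_k|F_k|^2\,\mathcal M(w_\rho*g)$, where $\mathcal M$ is the maximal operator over rectangles of size $\rho\times CN$ in all directions. By C\'ordoba's theorem \cite{Co}, $\|\mathcal M\|_{2\to2}\lesssim\log(2+N/\rho)$. By Parseval's identity, $\sum_k|F_k|^2\lesssim w_\rho*|F|^2$. The claim follows by duality.
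\end{proof}

For the rest of this section, $N\ge1$ and we assume that
\begin{equation}\label{eq:adm}
N=1,\qquad\text{or}\qquad r=1,\qquad\text{or}\qquad\supp\psi\subset\{\pm\eta>0\}\ \text{for one choice of sign}.
\end{equation}
In the third case we choose $\tilde\psi$ with the same property.

\begin{proposition}\label{prp:long}
Regard $v=(e^{itQ}\Psi f)_{|t|\le2N}$ as a function on $\sph$ with values in $L^2(dt/N)$. Then $\|v\|_{X_\rho}\lesssim(N/\rho)^\eps\|f\|_4$.
\end{proposition}

\begin{proof}
If $N=1$, use Minkowski's inequality, Corollary \ref{cor:inv} and \eqref{eq:Xsph}. Otherwise, replacing $T$ by $-T$ if necessary, we may assume that $r=1$ or $\supp\psi\subset\{\eta>0\}$. Put $K=\Lambda-T$ and $K'=r^2(\Lambda+T)$. Then
\[
Q^2=KK',\qquad 2P=K'-r^2K,\qquad K'=P+\sqrt{P^2+r^2Q^2}.
\]
So $K$ and $K'$ are homogeneous functions of $(Q,P)$. On $\supp\tilde\psi$ these functions are $\simeq1$ and smooth, uniformly in $r$. In particular $\Psi=\phi(hK,hK')$, with $\phi$ as in Lemma \ref{lem:euc}.

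For $\tau\in\RR^2$, let
\[
U(\tau)=e^{i(\tau_1K+\tau_2K')}=e^{i(\tau_1+r^2\tau_2)K}e^{2i\tau_2P}.
\]
The eigenvalues of $K$ are half-integers, so $e^{4\pi iK}=I$. By Corollary \ref{cor:inv} and rotation invariance, $U(\tau)\tilde\Psi$ is bounded on $X_\rho$ uniformly in $\tau\in\RR^2$. Using also the second part of that corollary, we obtain, for every $\tau$,
\begin{equation}\label{eq:avg}
\|v\|_{X_\rho}\lesssim\|U(\tau)v\|_{X_\rho}\lesssim\big\|(U(\tau+\tau')v)_{|\tau'|\le\rho}\big\|_{X_\rho},
\end{equation}
where the last function takes values in $L^2(dt\,d\tau'/(N\rho^2))$.

For $z\in\sph$ and a cell $\Omega$, define
\[
F_{z,\Omega}(\tau)=\one_\Omega\,W\big((U(\tau)\tilde\Psi f)_z\big)\in L^2(\Omega).
\]
This is a trigonometric polynomial in $\tau$. Checking on joint eigenfunctions, we see that
\[
\mathcal E_tF_{z,\Omega}(\tau)=\one_\Omega\,W\big((U(\tau)e^{itQ}\Psi f)_z\big).
\]
Lemma \ref{lem:euc} remains true for trigonometric polynomials if the integrals in $\tau$ are replaced by mean values over $\RR^2$: multiply by $\zeta(\tau/L)$ and let $L\to\infty$. Take the mean value of the fourth power of \eqref{eq:avg}, and apply the lemma to each $F_{z,\Omega}$. We get
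\[
\|v\|_{X_\rho}^4\lesssim(N/\rho)^\eps\sup_\tau\|U(\tau)\tilde\Psi f\|_{X_\rho}^4\lesssim(N/\rho)^\eps\|f\|_4^4 .\qedhere
\]
\end{proof}

Define the square function and the strips
\[
\cG f=\Big(\frac1N\int_{-N}^N|e^{itQ}\Psi f|^2\,dt\Big)^{1/2},\qquad \Sigma_u=\{u/2<|\theta|\le u\}.
\]

\begin{proposition}\label{prp:sq}
Let $0<a\le1$ and $R=a^3/h$. Then
\begin{align}
\|\cG f\|_{L^2(\Sigma_{ar})}&\lesssim a^{1/2}\|f\|_2,\label{eq:G2}\\
\|\cG f\|_{L^4(\Sigma_{ar})}&\lesssim a^{-1/2}\min\{R^{1/4},R^\eps\}N^\eps\|f\|_4,\label{eq:G4}\\
\|\cG f\|_{L^4(|\theta|>r)}&\lesssim(N/h)^\eps\|f\|_4,\label{eq:G4out}\\
\cG f(z)&\lesssim h^{-1/2}\min\big\{V(z,r)^{-1/2}\|f\|_2,\ N^\eps V(z,r)^{-1/4}\|f\|_4\big\}.\label{eq:Ginf}
\end{align}
\end{proposition}

\begin{proof}
With $v$ as in Proposition \ref{prp:long}, we have $\|v\|_2\lesssim\|f\|_2$ and
\[
(\cG f)^2\lesssim\int_{|t|\le c_1}|e^{itQ}\tilde\Psi v|^2\,dt .
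\]
Apply Lemma \ref{lem:par}(ii) and Proposition \ref{prp:osc} to the Hilbert-valued function $v$ in each chart, and integrate over the centres of the charts. The negligible terms are harmless by \eqref{eq:Xsph}, since $\cA_r|v|^2$ is essentially constant at scale $r$. Charts of type (I) meet $\Sigma_{ar}$ only if $a\simeq1$, in which case $R\simeq1/h$.

The bounds \eqref{eq:easy} give \eqref{eq:G2} and \eqref{eq:Ginf}; for the second term in the minimum, use \eqref{eq:Xsph} and Proposition \ref{prp:long} with $\rho=1$. The bound \eqref{eq:L4} and Proposition \ref{prp:long} give \eqref{eq:G4out}, and also \eqref{eq:G4} for $R\ge1$. If $R<1$, the two bounds \eqref{eq:easy} show that the integral of the fourth power over the strip in the chart $\kappa_z$ is $\lesssim ah^{-1}\|v_z\|_2^4=a^{-2}R\|v_z\|_2^4$. This completes the proof of \eqref{eq:G4}.
\end{proof}

Put $\gamma(p)=\frac12-\frac4{3p}$, so that $s(p)=\gamma(p)+1/2$ for $p\ge2$. Write $\langle u\rangle=\max\{u,1/u\}$.

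\begin{corollary}\label{cor:Lp}
Let $8/3<p<\infty$. There is $\alpha>0$ such that, for $0<a\le1$, $R=a^3/h$ and $a'>0$,
\begin{align}
(h/N)^{\gamma(p)}\|\cG(\one_{\Sigma_{a'r}}f)\|_{L^p(\Sigma_{ar})}&\lesssim(N\langle R\rangle\langle a'\rangle)^{-\alpha}\|f\|_p,\label{eq:in}\\
(h/N)^{\gamma(p)}\|\cG f\|_{L^p(|\theta|>r)}&\lesssim(h/N)^{\alpha}\|f\|_p .\label{eq:out}
\end{align}
\end{corollary}

\begin{proof}
We first show that, if $|f|\le1$ and $z=(\theta_0,\varphi_0)$, then
\begin{equation}\label{eq:infty}
\cG f(z)\lesssim h^{-1/2}N^{1/2+\eps},
\end{equation}
with an extra factor $\langle a'\rangle^{-1/4}$ if $|\theta_0|\le r$ and $f$ is supported in $\Sigma_{a'r}$.

Let $B=B(z,C_0Nr)$. The part of $f$ outside $B$ is handled by Lemma \ref{lem:off} and a dyadic decomposition in the distance. For the extra factor, note that $B(z,Dr)\cap\Sigma_{a'r}$ has measure $O(a'D^2r^3)$, and is empty unless $D\gtrsim a'$.

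For the part inside $B$, write $\cG(\one_Bf)=\cG\tilde\Psi(\one_Bf)$. We take $\tilde\psi$ of product form, so that $\tilde\Psi$ is bounded on all $L^q$ spaces. By \eqref{eq:Ginf}, it suffices to show that $\|\tilde\Psi(\one_Bf)\|_4^4\lesssim N^2V(z,r)$, with an extra factor $\langle a'\rangle^{-1}$ in the special case. If $|\theta_0|>Nr$, this holds because $|B|\lesssim N^2V(z,r)$. If $|\theta_0|\le Nr$, we claim that
\begin{equation}\label{eq:weight}
\|\tilde\Psi(\one_Bf)\|_4^4\lesssim\int_B(1+|\theta|/r)^{-2}|f|^4 .
\end{equation}
If $N=1$ or $r=1$, the weight is $\simeq1$ on $B$. In the third case of \eqref{eq:adm}, \eqref{eq:tan} shows that $(1+|\theta|/r)\tilde\Psi$ is bounded on $L^2$; take adjoints and interpolate with the $L^\infty$ bound for $\tilde\Psi$. This proves \eqref{eq:weight}. As $|\varphi-\varphi_0|\lesssim(Nr)^2$ on $B$, its right-hand side is $O(N^2r^3)$, and $O(N^2r^3\langle a'\rangle^{-1})$ in the special case. So \eqref{eq:infty} follows.

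We have $\gamma(2)=-1/6$, $\gamma(4)=1/6$ and $\gamma(\infty)=1/2$. For $p=2,4,\infty$, the constants in \eqref{eq:in} are therefore respectively
\[
(NR)^{1/6},\qquad N^{\eps-1/6}\min\{R^{1/12},R^{\eps-1/6}\},\qquad N^\eps\langle a'\rangle^{-1/4},
\]
and those in \eqref{eq:out} are $(N/h)^{1/6}$, $(N/h)^{\eps-1/6}$ and $(N/h)^\eps$. Since $8/3<p<\infty$, we can write $1/p=\vartheta_2/2+\vartheta_4/4$, with positive weights such that $\vartheta_2+\vartheta_4+\vartheta_\infty=1$ and $\vartheta_4>\vartheta_2$. The Riesz--Thorin theorem with these weights gives both estimates.
\end{proof}

\section{The multiplier theorem}\label{s:mult}

\begin{theorem}\label{thm:main}
Let $8/3<p<\infty$. For all multipliers $F$,
\[
\|F(\opL)\|_{p\to p}\lesssim\sup_{t\ge0}\|F(t\,\cdot)\beta\|_{B^{s(p)}_{2,\infty}} .
\]
\end{theorem}

This implies the positive parts of Theorems \ref{thm:MH} and \ref{thm:BR}. Indeed, the range $p<8/5$ follows by duality. If $8/5\le p\le8/3$ and $s>1/2$, choose $p_1>8/3$ with $s(p_1)\le s$, and interpolate between $p_1$ and $p_1'$. Finally, the function $(1-\cdot)_+^\delta$ belongs locally to $B^{\delta+1/2}_{2,\infty}$.

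\begin{proof}
Normalise the supremum to be $1$, write $\gamma=\gamma(p)>0$, and let $f$ be a finite sum of spherical harmonics.

\emph{Step 1: decomposition.} The spectrum of $\opL$ lies in $\{0\}\cup[1,\infty)$. Up to $F(0)$ times the projection onto the constants, we can thus write $F(\opL)=\sum F_\lambda(H/\lambda)$, with $\lambda\ge1/2$ dyadic. Here the $F_\lambda$ are supported in $[1/2,2]$ and bounded in $B^{\gamma+1/2}_{2,\infty}$.

Take $\beta_1\in C_c^\infty((1/4,4))$ equal to $1$ on $[1/2,2]$, and $\beta_2\in C_c^\infty((0,\infty))$ equal to $1$ on $[1/4,4]$. Put $f_\lambda=\beta_2(H/\lambda)f$. By \eqref{eq:LP},
\begin{equation}\label{eq:flam}
\sum\|f_\lambda\|_p^p\le\Big\|\Big(\sum|f_\lambda|^2\Big)^{1/2}\Big\|_p^p\lesssim\|f\|_p^p .
\end{equation}
Fourier inversion and Cauchy--Schwarz give
\[
|F_\lambda(H/\lambda)f|\lesssim\sum_{j\ge0}2^{-j\gamma}\Big(2^{-j}\int_{|t|\le2^j}|e^{itH/\lambda}\beta_1(H/\lambda)f_\lambda|^2\,dt\Big)^{1/2}.
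\]
In the $j$th term let $r_0=\min\{1,2^j/\lambda\}$, and insert the partition
\[
I=\beta_0(r_0T/\lambda)+\sum_\pm\sum_{r<r_0}\beta(\pm rT/\lambda),
\]
where $r$ is dyadic and $\beta_0\in C_c^\infty(\RR)$. For the first summand put $r=r_0$. In all cases put
\[
h=(32\lambda r)^{-1},\qquad N=2^j/(\lambda r),\qquad\text{so that}\quad h/N\simeq2^{-j}.
\]
Since $|m|\le\omega_{\ell,m}^2$, only terms with $h\le1$ occur. Each of them satisfies \eqref{eq:adm}, with one of three fixed functions $\psi$. Treating the three separately, we are left with
\begin{equation}\label{eq:dec}
|F_\lambda(H/\lambda)f|\lesssim\sum_{r,N}(h/N)^\gamma\cG f_\lambda,
\end{equation}
where $\cG$ depends on the dyadic parameters $\lambda,r,N$.

By \cite{Ch}, there are nested partitions of $\sph$, indexed by dyadic $\lambda$, into sets that have diameter $O(1/\lambda)$ and contain balls of radius $c/\lambda$. Let $\mathbb E_\lambda$ be the corresponding conditional expectations. For $g\ge0$ we have $\mathbb E_\lambda g\lesssim\cA_{1/\lambda}g\simeq\cA_{1/\lambda}\mathbb E_\lambda g$. If $v_\lambda=F_\lambda(H/\lambda)f$, then $|v_\lambda|^2=|\beta_1(H/\lambda)v_\lambda|^2\lesssim\cA_{1/\lambda}|v_\lambda|^2$. So \eqref{eq:LP} and \eqref{eq:Asum} give
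\[
\Big\|\sum v_\lambda\Big\|_p\lesssim\mathcal N(v),\qquad\text{where}\quad \mathcal N(v)=\Big\|\Big(\sum\mathbb E_\lambda|v_\lambda|^2\Big)^{1/2}\Big\|_p .
\]
The norm $\mathcal N$ is monotone, and $\mathcal N(u)\lesssim\|\sum|u_\lambda|\|_p$ for every sequence $u$, by \eqref{eq:Asum}. We estimate it separately on the parts of the terms in \eqref{eq:dec} where $|\theta|>r$ and where $|\theta|\le r$.

\emph{Step 2: the region $|\theta|>r$.} Fix $j$ and $N$. For each $j$ there are $O(j+1)$ values of $N$, and $\lambda$ now determines $r$. Let $u_\lambda=(h/N)^\gamma\one_{|\theta|>r}\cG f_\lambda$. By \eqref{eq:out}, $\|u_\lambda\|_p\lesssim2^{-j\alpha}\|f_\lambda\|_p$. Since $\cG$ is bounded on $L^2$ and $Nr=2^j/\lambda$, Lemma \ref{lem:off} gives
\[
\mathbb E_{\lambda/2^{j+1}}(u_\lambda^2)\lesssim2^{-2j\gamma}\cA_{Nr}|f_\lambda|^2 .
\]
We use the Burkholder--Rosenthal inequality \cite{Bu}: for $1\le q<\infty$ and a nonnegative sequence $(g_k)$ adapted to a filtration with conditional expectations $E_k$,
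\[
\Big\|\sum g_k\Big\|_q\lesssim\Big\|\sum E_{k-1}g_k\Big\|_q+\Big(\sum\|g_k\|_q^q\Big)^{1/q}.
\]
Apply it with $q=p/2$ to the functions $\mathbb E_\lambda(u_\lambda^2)$, along each residue class of $\log_2\lambda$ modulo $j+1$. By \eqref{eq:Asum} and \eqref{eq:flam},
\[
\mathcal N(u)^2\lesssim(j+1)(2^{-2j\gamma}+2^{-2j\alpha})\|f\|_p^2 .
\]
The resulting bounds for $\mathcal N(u)$ are summable in $N$ and $j$.

\emph{Step 3: the region $|\theta|\le r$.} Split the output into the strips $\Sigma_{ar}$ and the input into the strips $\Sigma_{a'r}$, with $a\le1$ and $a'$ dyadic. Fix $N$, $a'$ and $R=a^3/h$, so that $(\lambda,r)$ determines $a$. Put
\[
f_{\lambda,r}=\one_{\Sigma_{a'r}}f_\lambda,\qquad v_{\lambda,r}=(h/N)^\gamma\one_{\Sigma_{ar}}\cG f_{\lambda,r},\qquad A=(N\langle R\rangle\langle a'\rangle)^{-\alpha}.
\]
Let $n\ge p$ be an integer. We claim that
\begin{equation}\label{eq:claim}
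\Big\|\sum_{\lambda,r}v_{\lambda,r}\Big\|_p^p\lesssim A^{p/n}\sum_{\lambda,r}\|f_{\lambda,r}\|_p^p .
\end{equation}
This will complete the proof, because the last sum is $O(\|f\|_p^p)$ by \eqref{eq:flam}, and $A^{1/n}$ is summable in $N$, $R$, $a'$.

Distinct strips are disjoint, so it suffices to consider the terms with a given value of $ar$. For these $hr^3$ is constant and $r$ determines $\lambda$. Write $v_r$ and $f_r$ accordingly, and let $m_r=\|f_r\|_p$. By \eqref{eq:in}, $\|v_r\|_p\lesssim Am_r$.

Divide $\{|\theta|\le r\}$ into $r^{-2}$ congruent boxes $B$ by meridians, in such a way that the arcs for different $r$ are nested. Set
\[
m_{r,B}^p=\int(1+\dist(z,B)/r)^{-M}|f_r(z)|^p\,dz,\qquad k_r=r^3h^{4/3}.
\]
Then $\sum_Bm_{r,B}^p\lesssim m_r^p$, and $k_r$ is proportional to $1/r$. We have
\begin{equation}\label{eq:loc}
\|v_r\|_{L^q(B)}\lesssim(N\langle R\rangle)^Ck_r^{1/q-1/p}m_{r,B}\qquad(2\le q\le\infty).
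\end{equation}
Indeed, by Lemma \ref{lem:off} we may restrict $f_r$ to the $O(Nr)$-neighbourhood of $B$, where its $L^2$ norm is $\lesssim N^Cr^{3(1/2-1/p)}m_{r,B}$. The cases $q=2$ and $q=\infty$ then follow from \eqref{eq:G2} and \eqref{eq:Ginf}, and the others from H\"older's inequality.

Let $r\le r'$, and let $1/p_\pm=1/p\mp\eps_1$, with $\eps_1>0$ small and fixed. Summing over the boxes $B'$ of scale $r'$, we get
\[
\|v_rv_{r'}\|_{p/2}\le\Big(\sum_{B'}\|v_r\|_{L^{p_+}(B')}^p\Big)^{1/p}\Big(\sum_{B'}\|v_{r'}\|_{L^{p_-}(B')}^p\Big)^{1/p}.
\]
Since $p\le p_+$, the first sum does not decrease if we pass to the boxes of scale $r$. So \eqref{eq:loc} yields
\[
\|v_rv_{r'}\|_{p/2}\lesssim(N\langle R\rangle)^C(r/r')^{\eps_1}m_rm_{r'} .
\]
We also have the bound $A^2m_rm_{r'}$. A suitable geometric mean of the two is at most $A(r/r')^{\eps_2}m_rm_{r'}$, with $\eps_2>0$.

Finally, $(\sum v_r)^p\le(\sum v_r^{p/n})^n$. Expanding and using H\"older's inequality,
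\begin{align*}
\int\Big(\sum v_r\Big)^p&\lesssim\sum_{r_1\le\dots\le r_n}\|v_{r_1}v_{r_n}\|_{p/2}^{p/n}\prod_{1<i<n}\|v_{r_i}\|_p^{p/n}\\
&\lesssim A^{p/n}\sum_{r_1\le\dots\le r_n}(r_1/r_n)^{\eps_2p/n}\sum_{i=1}^nm_{r_i}^p\lesssim A^{p/n}\sum_rm_r^p .
\end{align*}
This proves \eqref{eq:claim}.
\end{proof}

\section{Sharpness}\label{s:sharp}

\begin{proposition}\label{prp:lower}
Let $\chi\in C_c^\infty((-3,3))$ be nonnegative and equal to $1$ on $[-2,2]$. For $2\le p\le\infty$ and large $\lambda$,
\[
\|\chi(H-\lambda)\|_{p\to p}\gtrsim\lambda^{\gamma(p)}.
\]
\end{proposition}

\begin{proof}
Let $J$ be the set of pairs $(\ell,m)$ such that $\lambda/2\le m\le\lambda$, $\ell-m$ is even, and $|\omega_{\ell,m}-\lambda|<3$. In this range, increasing $\ell$ by $2$ increases $\omega_{\ell,m}$ by less than $4$. So for each $m$ there is a pair in $J$ with $\chi(\omega_{\ell,m}-\lambda)=1$.

For $(\ell,m)\in J$, write $Y_{\ell,m}=y_{\ell,m}(\cos\theta)^{-1/2}v_{\ell,m}(\theta)e^{im\varphi}$, where $y_{\ell,m}$ is real, $v_{\ell,m}$ is even and $v_{\ell,m}(0)=1$. The classical value of the Legendre functions at the origin gives
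\[
y_{\ell,m}^2=\frac{2\ell+1}{4\pi}\,\frac{(\ell+m-1)!!}{(\ell+m)!!}\,\frac{(\ell-m-1)!!}{(\ell-m)!!}\simeq1,
\]
since $\ell\pm m\simeq\lambda$. The function $v=v_{\ell,m}$ solves
\[
v''+\big(\omega_{\ell,m}^2-m^2\tan^2\theta+(2\cos\theta)^{-2}\big)v=0 .
\]
This equation has no turning points in $|\theta|\le1/4$. There the Liouville--Green approximation gives
\begin{gather*}
v_{\ell,m}(\theta)=(1-m^2\lambda^{-2}\tan^2\theta)^{-1/4}\cos S(\theta,\omega_{\ell,m},m)+O(1/\lambda),\\
S(\theta,\omega,m)=\int_0^\theta(\omega^2-m^2\tan^2u)^{1/2}\,du ,
\end{gather*}
and $|S(\theta,\omega_{\ell,m},m)-S(\theta,\lambda,m)|\le4|\theta|\le1$.

Let $\chi_1\ge0$ be a nonzero even smooth function supported in $1/8\le|\theta|\le1/4$, and put
\[
f=\chi_1(\theta)(\cos\theta)^{-1/2}\sum_{\lambda/2\le m\le\lambda}\cos S(\theta,\lambda,m)\,e^{im\varphi}.
\]
On $\supp\chi_1$ we have $|\partial_m^2S|\simeq1/\lambda$. By van der Corput's second derivative test, $\|f\|_\infty\lesssim\lambda^{1/2}$.

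Since $f$ is even in $\theta$, it is orthogonal to $Y_{\ell,m}$ when $\ell-m$ is odd. For $(\ell,m)\in J$, write the product of the two cosines as a sum. The term with the sum of the phases contributes $O(1/\lambda)$, and the other one is positive. Hence $\langle f,Y_{\ell,m}\rangle=c_{\ell,m}y_{\ell,m}$, with $c_{\ell,m}>0$ and $c_{\ell,m}\simeq1$. Thus
\[
\chi(H-\lambda)f=(\cos\theta)^{-1/2}\sum_{(\ell,m)\in J}\chi(\omega_{\ell,m}-\lambda)\,c_{\ell,m}\,y_{\ell,m}^2\,v_{\ell,m}(\theta)e^{im\varphi}.
\]
Now $S(\theta,\omega_{\ell,m},m)=\lambda\theta+O(|\theta|+\lambda|\theta|^3)$. For small $c$, every factor $v_{\ell,m}(\theta)e^{im\varphi}$ therefore has real part at least $1/4$ on the set
\[
\{|\theta|\le c\lambda^{-1/3},\ \cos\lambda\theta\ge1/2,\ |\varphi|\le c/\lambda\},
\]
which has measure $\simeq\lambda^{-4/3}$. So $\|\chi(H-\lambda)f\|_p\gtrsim\lambda^{1-4/(3p)}\gtrsim\lambda^{\gamma(p)}\|f\|_p$.
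\end{proof}

\begin{proof}[Proof of necessity in Theorems \ref{thm:MH} and \ref{thm:BR}]
By duality we may assume that $p\ge2$. Since $1$ is an eigenvalue of $\opL$, the estimate \eqref{eq:MH} bounds $|F(1)|$, and this forces $s>1/2$.

Let $F(u)=\chi(\sqrt{u+1/4}-\lambda)$, a smooth bump of width $\simeq\lambda$ near $u=\lambda^2$. The right-hand side of \eqref{eq:MH} is then $O(\lambda^{s-1/2})$. Proposition \ref{prp:lower} gives $s\ge\gamma(p)+1/2=s(p)$.

Suppose now that the means of order $\delta$ are uniformly bounded on $L^p$. Let $F^{(\delta+1)}$ be the Weyl derivative of order $\delta+1$ of the same function $F$. It vanishes for $u\ge(\lambda+3)^2$, and is $O(\lambda^{-\delta-1}(1+|u-\lambda^2|/\lambda)^{-\delta-2})$. The formula
\[
F(\opL)=c_\delta\int_0^\infty F^{(\delta+1)}(u)\,u^\delta\,(1-\opL/u)_+^\delta\,du
\]
shows that $\|F(\opL)\|_{p\to p}\lesssim\lambda^\delta$. Hence $\delta\ge\gamma(p)$.

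Finally, $\opL$ is elliptic off the equator. By transplantation \cite{Mi,KST}, the Euclidean Bochner--Riesz means of order $\delta$ are therefore bounded on $L^p(\RR^2)$. This excludes $\delta=0$ for $p\ne2$, by Fefferman's theorem \cite{F}. It also excludes $\delta=1/2$ for $p=\infty$, since the Euclidean kernel of that order is not integrable.
\end{proof}

\end{document}
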